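\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\Mod}[1]{\,(\mathrm{mod}\ #1)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
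\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A Second Moment Bound for $\GL(n)$ $L$-functions in the Depth Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL(n)$ over $\Q$, with $n\geq 3$. We show that the second moment of the central values of its twists by the primitive characters modulo $q$ is $O(q^{n/2-\delta})$, as $q$ runs through the powers of a fixed unramified prime. This is an unconditional power saving over the large sieve in every degree. It is deduced from the bound $d^{n/2+\varepsilon}$ for the second moment along a coset of the characters modulo a large divisor $d$ of $q$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of Results}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n)$ over $\Q$. The approximate functional equation and the mean value theorems for Dirichlet polynomials give, for $n\geq2$,
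\begin{equation}\label{eq:trivial}
\int_0^T |L(\tfrac12+it,\pi)|^2\,dt\ll T^{\frac n2+\varepsilon},
\qquad
\sideset{}{^*}\sum_{\chi\Mod q}|L(\tfrac12,\pi\otimes\chi)|^2\ll q^{\frac n2+\varepsilon}.
\end{equation}
For $n=2$ these bounds are essentially sharp. For $n\geq 3$ the true exponent should still be $1$, but it is difficult to lower $n/2$ at all. One reason is that a single term of \eqref{eq:trivial} already recovers the convexity bound.

In degree three, Pal \cite{Pal} obtained the first power saving on the critical line. Dasgupta, Leung and Young \cite{DLY} then proved the following.

\begin{prop}
If $\pi$ comes from a Hecke--Maass cusp form for $\SL_3(\Z)$, then for $T\geq2$,
\begin{equation*}
\int_0^T |L(\tfrac12+it,\pi)|^2\,dt\ll_{\pi,\varepsilon} T^{\frac43+\varepsilon}.
\end{equation*}
\end{prop}

For a general cusp form of degree $n\geq4$, we know of no published power saving in either bound of \eqref{eq:trivial}. See the introduction of \cite{Li} for a recent mention of the problem. Individual values are better understood, through the following result of Hu and Nelson \cite{HN2}.

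\begin{prop}\label{prop:HN}
For each $n$ there is $\delta>0$ such that $L(\frac12,\pi\otimes\chi)\ll_\pi q^{n/4-\delta}$ whenever the conductor $q$ of $\chi$ is a square and is coprime to the conductor of $\pi$.
\end{prop}

This does not improve \eqref{eq:trivial}, since it leaves open the possibility that most of the twists have size $q^{n/4-1/2}$. Our main theorem gives a power saving in the second moment, in every degree, for prime power moduli.

\begin{theorem}\label{thm:main}
For each $n\geq3$ there is $\delta=\delta(n)>0$ with the following property. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n)$ over $\Q$, let $p$ be a prime at which $\pi$ is unramified, and let $q$ be a power of $p$. Then
\begin{equation*}
\sideset{}{^*}\sum_{\chi\Mod q}|L(\tfrac12,\pi\otimes\chi)|^2\ll_{\pi,p} q^{\frac n2-\delta}.
\end{equation*}
\end{theorem}

Neither self-duality nor the Ramanujan conjecture is assumed. We obtain the theorem from a bound along cosets.

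\begin{theorem}\label{thm:coset}
For each $n\geq 3$ there is $\delta_0=\delta_0(n)>0$ with the following property. Let $\pi,p,q$ be as in Theorem \ref{thm:main}, let $\alpha$ be a primitive character modulo $q$, and let $d\mid q$ satisfy $q^{1-\delta_0}\leq d<q$. Then
\begin{equation}\label{eq:coset}
\sum_{\eta\Mod d}|L(\tfrac12,\pi\otimes\alpha\eta)|^2\ll_{\pi,p,\varepsilon} d^{\frac n2+\varepsilon}.
\end{equation}
\end{theorem}

So the coset obeys the bound that \eqref{eq:trivial} gives for characters of conductor $d$, although its members have conductor $q$. The primitive characters modulo $q$ form at most $q/d$ such cosets. Taking $d\asymp q^{1-\delta_0}$ therefore gives Theorem \ref{thm:main} for any $\delta<(\frac n2-1)\delta_0$.

Keeping one term of \eqref{eq:coset} gives a subconvex bound, proved without an amplifier. For square $q$ such a bound is contained in Proposition \ref{prop:HN}, and for $n=3$ see Sun and Zhao \cite{SZ}.

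\begin{coro}
For $\pi,p,q,\alpha$ as above, $L(\frac12,\pi\otimes\alpha)\ll_{\pi,p,\varepsilon} q^{(1-\delta_0)n/4+\varepsilon}$.
\end{coro}

\begin{remark}
The exponent $\delta_0$ is effective but very small, and we do not compute it. The proof uses many scales between $1$ and $q$, and it does not apply to prime moduli.
\end{remark}

\subsection{Notations}
We fix $\pi$ and $p$. Implied constants may depend on $\pi$, $p$ and $\varepsilon$, but those written $O_n(\cdot)$ depend on $n$ alone. A star restricts a sum to primitive characters. The letters $P,Q,R,T$ from now on denote powers of $p$ greater than $1$.

Put $r=n-1$, $G=\GL_n$ and $H=\GL_r$. We embed each $\GL_i$ in the upper left corner of $G$, and write $B_i$ and $U_i$ for its upper triangular and upper unipotent subgroups. For a column $x$ of length $r$, let $u(x)=\left(\begin{smallmatrix}1_r&x\\0&1\end{smallmatrix}\right)$. The standard row vectors are $e_1,e_2,\dots$, and $\one=(1,\dots,1)$. We put
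\begin{equation*}
M=M_n(\Z_p),\quad K=G(\Z_p),\quad K_i(R)=1+RM_i(\Z_p),\quad K(R)=K_n(R),\quad K^p=\prod_{\ell\neq p}G(\Z_\ell).
\end{equation*}
For $g\in G(\Q_p)$, let $\|g\|=|g|\,|g^{-1}|$, where $|g|$ is the largest absolute value of an entry.

The space $\cX=\A^\times G(\Q)\backslash G(\A)$ carries its invariant probability measure. We write $[H]=H(\Q)\backslash H(\A)$. Its subsets $[H]^1$ and $[H]_y$ are defined by $|\det h|=1$ and by $y\leq|\det h|\leq2y$. Averages over compact groups and their cosets are denoted by $\mathbb E$. For a function $F$ on $\cX$ and a compact open subgroup $J$ of $G(\Q_p)$, we put
\begin{equation*}
F_J(x)=\mathbb{E}_{k\in J}\,F(xk).
\end{equation*}
Finally, $\psi$ is the standard character of $\Q\backslash\A$. It is extended to $U_i$ by $\psi(u)=\psi(\sum_j u_{j,j+1})$.

\subsection{Sketch of Proof}
Take $Q^2\asymp q$. The $r$-th power of the sum in \eqref{eq:coset} is a second moment of $L(\frac12,\pi\times E)$, where $E$ runs through the Eisenstein series on $H$ induced from $r$ characters $\chi_1,\dots,\chi_r$ of the coset. Each $\chi_j$ has a parameter $c_j$ modulo $Q$, which describes it on $1+Q\Z_p$.

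In Section \ref{sec:local} we choose a unit vector $\phi_Q\in\pi$ attached to a regular nilpotent matrix $\xi$. The function $h\mapsto\phi_Q(hu(x))$ on $[H]$ detects those $E$ for which
\begin{equation}\label{eq:poly}
\prod_{j=1}^r(X-c_j)\equiv X^r-x_rX^{r-1}-\dots-x_1\pmod Q.
\end{equation}
Along a coset the $c_j$ agree modulo $q/d$. A polynomial whose roots cluster in this way lies in a set of density $(d/q)^{1+2+\dots+r}=(d/q)^{nr/2}$. For $r\geq2$ this is smaller than the density $(d/q)^r$ of the tuples of roots, and the difference is our saving. To make use of it we must show that the mass of $\phi_Q$ does not favour a thin set of $x$. This is the content of the next theorem.

\begin{theorem}\label{thm:red}
There are $A,c>0$, depending only on $n$, such that for $R\leq Q^c$, $x_0\in\Z_p^r$ and $y>0$,
\begin{equation}\label{eq:red}
\mathbb{E}_{x\in x_0+R\Z_p^r}\int_{[H]_y}|\phi_Q(hu(x))|^2\,dh\ll 1+R^A(y+y^{-1})^AQ^{-c}.
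\end{equation}
\end{theorem}

Theorem \ref{thm:red} is an equidistribution statement for the measure $|\phi_Q|^2dx$. We use two properties of this measure. It is invariant, up to a power of $Q$, under the centralizer of $\xi$ (Lemma \ref{lem:inv}). Also, none of its $G(\Q_p)$-translates loses mass to the cusp (Lemma \ref{lem:cusp}).

In Section \ref{sec:equi} we measure concentration by a sum of logarithmic densities over many scales. A supermodular inequality shows that translating by a suitable diagonal matrix contracts this sum by a fixed factor, up to a bounded error. Since $\phi_Q$ is such a translate of another form with the same two properties, the step can be iterated. It follows that $|\phi_Q|^2dx$ has nearly full dimension, and decay of matrix coefficients finishes the proof.

\subsection{Related Work}
Restricting a moment to a coset, on which the parameter $c_j$ is nearly constant, is a technique of Petrow and Young \cite{PY}. Dasgupta \cite{Das} carried it out for cusp forms on $\GL(2)$, and obtained \eqref{eq:coset} with $n=2$, $q=p^3$ and $d=p^2$, uniformly in $p$.

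The closest work in method is that of Nelson and Venkatesh \cite{NV}. They evaluate averages of Gan--Gross--Prasad periods over the smaller group, on compact quotients, by applying Ratner's theorem to the centralizer of a regular nilpotent element. Their result has no rate. Theorem \ref{thm:red} is a $p$-adic upper bound of the same kind which holds at polynomially small scales. The vectors of Section \ref{sec:local} are essentially Howe vectors, and are used in this form by Hu and Nelson \cite{HN1,HN2}.

The plan of first raising the dimension of a measure and then using a spectral gap follows Lindenstrauss, Mohammadi and Wang \cite{LMW}, and its last step goes back to Venkatesh \cite{Ven}. Submodular inequalities are used to control dimension by B\'enard and He \cite{BH} and by Lin \cite{Lin}. The combinatorial step in our version is discrete midpoint convexity, as in Murota \cite{Mur}. We prove everything that we need from this circle of ideas.

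\section{Preliminary Results on Automorphic Forms}
We collect here the known results that enter the proof.

\subsection{Standard Forms}
Fix a parity $\kappa\in\{0,1\}$. For a prime $\ell\neq p$, let $W_\ell$ be the essential Whittaker function of $\pi_\ell$ \cite{JPSS,Mat}. Let $W_\infty$ be $\sgn(\det)^\kappa$ times the Whittaker newform of $\pi_\infty\otimes\sgn^\kappa$ \cite{Hum}. It is an $\mathrm{O}(n)$-finite Whittaker function of $\pi_\infty$. By Bernstein \cite{Ber}, the formula
\begin{equation}\label{eq:norm}
\|W\|^2=\int_{U_r(\Q_p)\backslash H(\Q_p)}|W(h)|^2\,dh
\end{equation}
defines a $G(\Q_p)$-invariant norm on the Whittaker model of $\pi_p$. In particular $W$ is determined by its restriction to $H(\Q_p)$.

Let $\phi_W\in\pi$ be the cusp form with Whittaker function $c_\pi W\prod_{v\neq p}W_v$. Since $\pi_p$ is irreducible, we may choose the constant $c_\pi$ so that $\int_\cX|\phi_W|^2=\|W\|^2$ for all $W$. We call $\phi_W$ \emph{standard} if $\|W\|=1$. Right translation by $G(\Q_p)$ preserves the set of standard forms.

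\subsection{Rankin--Selberg Unfolding}
Let $\mathcal S$ consist of $\infty$, $p$ and the ramified primes of $\pi$, and write $L^{\mathcal S}(s,\pi\times\tilde\pi)=\sum a(m)m^{-s}$. Let $\Phi$ be the Schwartz function on $\A^n$ which is the standard Gaussian at $\infty$ and the indicator function of $\Z_\ell^n$ at each prime $\ell$. For the following, see \cite{JS,Cog}.

\begin{prop}\label{prop:RS}
We have $a(m)\geq0$, and $\sum_{m\leq x}a(m)\ll x$ for all $x>0$. Let $\phi$ be standard, let $W_{\mathcal S}$ be the product of its local Whittaker functions over $\mathcal S$, and let $\omega\geq0$ be measurable. Up to a fixed constant factor,
\begin{equation*}
\int_\cX|\phi(g)|^2\int_{\Q^\times\backslash\A^\times}\sum_{0\neq v\in\Q^n}\Phi(zvg)\,\omega(|\det zg|)\,d^\times z\,dg
=\sum_m a(m)\int|W_{\mathcal S}(g)|^2\Phi_{\mathcal S}(e_ng)\,\omega\Big(\frac{|\det g|}{m}\Big)dg,
\end{equation*}
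where the last integral is over $U_n(\Q_{\mathcal S})\backslash G(\Q_{\mathcal S})$. The integral $\int|W_{\mathcal S}(g)|^2\Phi_{\mathcal S}(e_ng)|\det g|\,dg$ converges.
\end{prop}

The value of this last integral is the same for all standard forms. Indeed, by the Iwasawa decomposition and the invariance of \eqref{eq:norm}, its factor at $p$ is a fixed multiple of $\|W\|^2$.

\subsection{Eisenstein Series}
For a primitive character $\chi$ modulo $q>1$ with $\chi(-1)=(-1)^\kappa$, put
\begin{equation*}
\Lambda(s,\chi)=L(s,\pi_\infty\otimes\sgn^\kappa)L(s,\pi\otimes\chi).
\end{equation*}
The archimedean factor is holomorphic and non-zero for $\Re s\geq\frac12$, and the Euler factor at $p$ is $1$. We also regard $\chi$ as an idele class character.

Let $\bchi=(\chi_1,\dots,\chi_r)$ be a tuple of such characters, and let $t\in\R^r$. Let $f=\otimes f_v$ be a flat section of the representation of $H(\A)$ unitarily induced from $(\chi_j|\cdot|^{it_j})_j$. We take $f_\ell=1$ on $H(\Z_\ell)$ for $\ell\neq p$ and $f_\infty=\sgn(\det)^\kappa$ on $\mathrm O(r)$, and we require $\mathbb E_{k\in H(\Z_p)}|f_p(k)|^2=1$. Let $E(h,t)$ be its Eisenstein series. For a standard form $\phi=\phi_W$, define
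\begin{equation*}
I(t)=\int_{[H]}\phi(h)E(h,t)\,dh,\qquad I_y(t)=\int_{[H]^1}\phi(hz_y)E(h,t)\,dh,
\end{equation*}
where $z_y=y^{1/r}1_r\in H(\R)$. With $\mathfrak a=\{t\in\R^r:\sum t_j=0\}$, we have
\begin{equation}\label{eq:mellin}
I(t+s\one)=\int_0^\infty I_y(t)\,y^{is}\,\frac{dy}{y}\qquad(t\in\mathfrak a,\ s\in\R).
\end{equation}

\begin{prop}\label{prop:period}
Up to a constant factor of fixed non-zero absolute value,
\begin{equation*}
I(t)=Z(t)\,\frac{\prod_j\Lambda(\frac12+it_j,\chi_j)}{\prod_{j<j'}\Gamma_\R(1+it_j-it_{j'})L(1+it_j-it_{j'},\chi_j\overline{\chi_{j'}})}.
\end{equation*}
Here $\chi_j\overline{\chi_{j'}}$ is taken modulo $q$, and, with $w_0$ the antidiagonal permutation matrix in $H$,
\begin{equation*}
Z(t)=\int_{U_r(\Q_p)\backslash H(\Q_p)}W(h)W_f(h)\,dh,\qquad W_f(h)=\int_{U_r(\Q_p)}f_p(w_0uh)\psi_p(u)\,du.
\end{equation*}
The integrals are understood by analytic continuation where necessary.
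\end{prop}

This is the $\GL(n)\times\GL(n-1)$ unfolding \cite{Cog}. The local integrals away from $p$ are evaluated by the test vector theorems of \cite{JPSS,Mat} and \cite{Hum}, which say that the newform integrated against a normalized spherical Whittaker function gives the local $L$-factor. The denominator comes from that normalization.

The spectral decomposition of $L^2([H]^1)$ (see \cite{MW}) gives Bessel's inequality in the following form.

\begin{prop}\label{prop:bessel}
Take any set of tuples $\bchi$, and one section $f$ as above for each. Then
\begin{equation*}
\sum_{\bchi}\int_{\mathfrak a}|I_y(t)|^2\,dt\ll\int_{[H]^1}|\phi(hz_y)|^2\,dh.
\end{equation*}
\end{prop}

\subsection{Decay of Matrix Coefficients}
We need a weak form of Theorem 1.1 of Oh \cite{Oh}.

\begin{prop}\label{prop:Oh}
Let $n\geq3$, and consider a unitary representation of $\SL_n(\Q_p)$ with no non-zero invariant vector. If the $\SL_n(\Z_p)$-translates of $v$ span a space of dimension at most $D$, then $|\langle gv,v\rangle|\ll D\|g\|^{-1/4}\langle v,v\rangle$.
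\end{prop}

\section{Local Analysis}\label{sec:local}

\subsection{Eigenvectors of Congruence Subgroups}
For $\tau\in M_i(\Z_p)$, put
\begin{equation*}
\theta_\tau(1+Y)=\psi_p\big(Q^{-2}\tr(\tau Y)\big)\qquad(1+Y\in K_i(Q)).
\end{equation*}
This depends only on $\tau$ modulo $Q$, and these are all the characters of the abelian group $K_i(Q)/K_i(Q^2)$. A \emph{$\tau$-vector} is a vector on which $K_i(Q)$ acts by $\theta_\tau$. An element $k\in\GL_i(\Z_p)$ takes $\tau$-vectors to $k\tau k^{-1}$-vectors.

We call $\tau$ \emph{Hessenberg} if $\tau_{j+1,j}=1$ for all $j$ and the entries below these vanish. In that case the matrix with columns $\tau^j e_1^{\mathsf T}$, $0\leq j<i$, lies in $U_i(\Z_p)$ and conjugates $\tau$ to a companion matrix. Hence two Hessenberg matrices with the same characteristic polynomial modulo $Q$ are conjugate modulo $Q$ under $U_i(\Z_p)$.

Put $a_Q=\diag(Q^{-2r},\dots,Q^{-4},Q^{-2})\in H(\Q_p)$ and $\psi_Q(u)=\psi_p(a_Qua_Q^{-1})=\psi_p(Q^{-2}\sum_j u_{j,j+1})$. For Hessenberg $\tau$, the characters $\theta_\tau$ and $\psi_Q$ agree on $U_i\cap K_i(Q)$.

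\begin{lemma}\label{lem:vectors}
\begin{itemize}
\item[(a)] Let $\omega_1,\dots,\omega_i$ be characters of $\Q_p^\times$ with $\omega_j(1+x)=\psi_p(c_jx/Q^2)$ for $x\in Q\Z_p$, and let $k_0\in\GL_i(\Z_p)$. The representation induced from the $\omega_j$ has a $\tau$-vector not vanishing at $k_0$ if and only if $k_0\tau k_0^{-1}$ is upper triangular modulo $Q$ with diagonal $(c_1,\dots,c_i)$. The vector can then be taken to have support $B_ik_0K_i(Q)$.
\item[(b)] Let $\tau\in M$ be Hessenberg, and let $W$ be a $\tau$-vector in the Whittaker model of $\pi_p$. Then the restriction of $W$ to $H(\Q_p)$ is supported on $U_ra_QK_r(Q)$. In particular $W$ is unique up to a scalar.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The two transformation laws on $B_ik_0K_i(Q)$ are compatible exactly when $\tr(k_0\tau k_0^{-1}Y)\equiv\sum c_jY_{jj}$ modulo $Q^2$ for all upper triangular $Y\in QM_i(\Z_p)$. This is the stated condition.

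(b) Put $W'(g)=W(a_Qg)$, so that $W'(ug)=\psi_Q(u)W'(g)$. Suppose that $W'(h)\neq0$ with $h\in\GL_i(\Q_p)$ and $1\leq i\leq r$. Multiply $h$ on the right by the unipotent matrix having $x\in Q\Z_p^i$ above the diagonal in column $i+1$. The two transformation laws give $\psi_p(Q^{-2}e_ihx)=\psi_p(Q^{-2}e_ix)$. So the last row of $h$ is congruent to $e_i$ modulo $Q$. It follows that $h\in U_ih'K_i(Q)$ for some $h'\in\GL_{i-1}(\Q_p)$, and $W'(h')\neq0$. Induction on $i$ gives $h\in U_iK_i(Q)$.
\end{proof}

Let $\xi\in M$ have ones just below the diagonal and zeros elsewhere. Since $\pi_p$ is generic and unramified, it is a full unramified principal series. The antidiagonal permutation matrix conjugates $\xi$ to a strictly upper triangular matrix. By Lemma \ref{lem:vectors}, $\pi_p$ therefore has a unit $\xi$-vector $W_Q$, unique up to a scalar. We define
\begin{equation*}
\phi_Q=\phi_{W_Q}.
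\end{equation*}
For $x\in\Z_p^r$, the translate $u(x)W_Q$ is a $\tau(x)$-vector, where $\tau(x)=u(x)\xi u(x)^{-1}$. This matrix is Hessenberg. Its upper left $r\times r$ block $\tau_H(x)$ is the companion matrix of $X^r-x_rX^{r-1}-\dots-x_1$.

\subsection{The Local Integral}
Suppose that $q\mid Q^2$. For a character $\chi$ modulo $q$, the map $x\mapsto\chi_p(1+x)$ is additive on $Q\Z_p$. We may thus define $c(\chi)$ modulo $Q$ by
\begin{equation}\label{eq:postnikov}
\chi_p(1+x)=\psi_p(-c(\chi)x/Q^2)\qquad(x\in Q\Z_p).
\end{equation}

\begin{lemma}\label{lem:zeta}
Let $W=u(x)W_Q$, and suppose that \eqref{eq:poly} holds with $c_j=c(\chi_j)$. Then $f_p$ can be chosen so that
\begin{equation*}
|Z(t)|^2\asymp Q^{-r^2},\qquad Z(t+s\one)=Q^{inrs}Z(t)\qquad(t\in\R^r,\ s\in\R).
\end{equation*}
\end{lemma}

\begin{proof}
Some $u_0\in U_r(\Z_p)$ conjugates $\tau_H(x)$, modulo $Q$, to the lower bidiagonal Hessenberg matrix with diagonal $(c_r,\dots,c_1)$. By Lemma \ref{lem:vectors}(a) with $k_0=w_0u_0$, there is a $(-\tau_H(x))$-vector $f_p$ supported on $B_rw_0u_0K_r(Q)$. Its restriction to $H(\Z_p)$ does not depend on $t$. Put $\nu=r(r-1)/2$. Our normalization gives $|f_p(w_0u_0)|^2\asymp Q^{\nu}$.

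Let $\beta$ be the factor by which conjugation by $a_Q$ multiplies Haar measure on $U_r(\Q_p)$. A change of variable gives
\begin{equation*}
W_f(a_Q)=\beta^{1/2}\prod_{j}\chi_{j,p}(Q^{-2j})Q^{2ijt_j}\int_{U_r(\Q_p)}f_p(w_0u)\psi_Q(u)\,du.
\end{equation*}
By the Iwahori factorization of $K_r(Q)$, the integrand is supported on $u_0(U_r\cap K_r(Q))$. It is constant on this set, which has measure $Q^{-\nu}$. Hence $|W_f(a_Q)|^2\asymp\beta Q^{-\nu}$.

By Lemma \ref{lem:vectors}(b), the product $WW_f$ is supported on $U_ra_QK_r(Q)$, and it is constant there. The volume of this set in $U_r\backslash H$ is $\mathsf v\asymp Q^{-r^2}\beta^{-1}Q^{\nu}$. Thus $Z(t)=\mathsf v\,W(a_Q)W_f(a_Q)$, while $\mathsf v\,|W(a_Q)|^2=\|W\|^2=1$. So $|Z(t)|^2=\mathsf v\,|W_f(a_Q)|^2\asymp Q^{-r^2}$. The second claim follows from $\sum_{j\leq r}2j=nr$.
\end{proof}

\subsection{Invariance under the Centralizer}
The centralizer of $\xi$ in $G(\Q_p)$ is $\Q_p[\xi]^\times$.

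\begin{defi}
A standard form $\phi$, with $F=|\phi|^2$, is \emph{$T$-invariant} if $\mathbb E_{k\in K(T)}F(xkz)=F_{K(T)}(x)$ for all $x\in\cX$ and all $z\in\Q_p[\xi]^\times$ with $\|z\|\leq T$.
\end{defi}

Let $\phi$ and $z$ be as in the definition. By averaging further, we get
\begin{equation}\label{eq:inv}
F_{z^{-1}Jz}(xz)=\mathbb E_{k\in J}F(xkz)=F_J(x),\qquad\int_\cX F(x)\Psi(xz)\,dx=\int_\cX F(x)\Psi(x)\,dx
\end{equation}
for every compact open subgroup $J\supset K(T)$ and every bounded right $K(T)$-invariant function $\Psi$.

\begin{lemma}\label{lem:inv}
If $T^2\leq Q$, then $\phi_Q$ is $T$-invariant.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the span of the $K(T)$-translates of $W_Q$. An endomorphism of $\mathcal V$ commuting with $K(T)$ preserves the line of $\xi$-vectors, and so is a scalar. Hence $\mathcal V$ is irreducible. By Schur orthogonality, $\mathbb E_{k\in K(T)}|\phi_W(xk)|^2$ is the same for all unit vectors $W\in\mathcal V$. It therefore suffices to show that $zW_Q\in\mathcal V$.

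We have $z^{-1}K(QT)z\subset K(Q)$, and $z$ commutes with $\xi$. So $K(QT)$ acts on $zW_Q$ by $\theta_\xi$. Decomposing under $K(Q)/K(Q^2)$, we write $zW_Q$ as a sum of non-zero $\tau$-vectors with $\tau\equiv\xi$ modulo $Q/T$. Each of these, viewed in the induced model, is non-zero somewhere on $K$. By Lemma \ref{lem:vectors}(a), $\tau^n\equiv0$ modulo $Q$.

The matrix $k$ with columns $\tau^je_1^{\mathsf T}$, $0\leq j<n$, now lies in $K(Q/T)\subset K(T)$ and satisfies $\tau k\equiv k\xi$ modulo $Q$. So every $\tau$-vector is a multiple of $kW_Q$, which lies in $\mathcal V$.
\end{proof}

\section{Reduction of Theorem \ref{thm:coset} to Theorem \ref{thm:red}}
We assume Theorem \ref{thm:red} in this section. We may suppose that $\delta_0$ is small and $q$ is large. Choose $Q$ with $Q^2\in\{q,pq\}$. It is enough to treat the set $\mathcal C$ of those characters $\alpha\eta$ which have a given parity $\kappa$. They are all primitive, since $d<q$.

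\subsection{Dirichlet Polynomials}
For $N>0$, put
\begin{equation*}
D_\chi(N)=\frac1{2\pi}\int_\R\Lambda(\tfrac12+it,\chi)N^{it}e^{-t^2}\,dt.
\end{equation*}
Let $\mathfrak q\asymp q^n$ be the common conductor of the $\pi\otimes\chi$. The functional equation gives $|D_\chi(N)|=|D_\chi(\mathfrak q/N)|$. By Fourier inversion,
\begin{equation}\label{eq:afe}
|L(\tfrac12,\pi\otimes\chi)|\ll\int_0^{\sqrt{\mathfrak q}}|D_\chi(N)|\,\frac{dN}N.
\end{equation}

The convexity bound gives $D_\chi(N)\ll q^n$ for all $N$. Shifting the contour gives
\begin{equation*}
D_\chi(N)=\sum_m\frac{\lambda_\pi(m)\chi(m)}{\sqrt m}\,V_\kappa\Big(\frac mN\Big),
\end{equation*}
where $V_\kappa$ is a fixed bounded function of rapid decay. So $D_\chi(N)\ll_B N^B$ for $N\leq1$ and every $B>0$. For $N\geq1$, orthogonality of characters and the bound $\sum_{m\leq x}|\lambda_\pi(m)|^2\ll x^{1+\varepsilon}$ give $\sum_{\chi\in\mathcal C}|D_\chi(N)|^2\ll N^\varepsilon(q+N)$.

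Since $q\leq d^{n/2}$, this disposes of $N\leq d^{n/2}$. By \eqref{eq:afe} and Minkowski's inequality, it remains to show that
\begin{equation}\label{eq:goal}
\sum_{\bchi\in\mathcal C^r}\prod_{j=1}^r|D_{\chi_j}(N)|^2\ll d^{\frac{nr}2+\varepsilon}\qquad(d^{n/2}\leq N\leq\sqrt{\mathfrak q}).
\end{equation}

\subsection{Passing to Periods}
The denominator in Proposition \ref{prop:period} has poles when two of the $\chi_j$ coincide. To cancel them we introduce
\begin{equation*}
\Pi(t)=\prod_{j<j'}\big(1-q^{in(t_j-t_{j'})}\big),\qquad
\mathcal D(\bchi)=\frac1{(2\pi)^r}\int_{\R^r}\Pi(t)\prod_j\Lambda(\tfrac12+it_j,\chi_j)N^{it_j}e^{-t_j^2}\,dt.
\end{equation*}
Expand the product $\Pi(t)$. Each term other than $1$ contributes $\pm\prod_jD_{\chi_j}(Nq^{nm_j})$, where $(m_j)$ is a non-empty sum of positive roots. Some $m_j$ is then negative, and for it $Nq^{nm_j}\ll q^{-n/2}$. Therefore, for every $B>0$,
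\begin{equation}\label{eq:DD}
\mathcal D(\bchi)=\prod_jD_{\chi_j}(N)+O_B(q^{-B}).
\end{equation}

Let $\Xi(t)$ be the product of $\Pi(t)$ and the denominator in Proposition \ref{prop:period}. It is invariant under $t\mapsto t+s\one$. For any character $\chi$ modulo $q$ and real $v\neq0$ we have $L(1+iv,\chi)\ll|v|^{-1}+\log(q(2+|v|))$. It follows that $\Xi(t)\ll q^\varepsilon$ uniformly in $t$.

Given $\bchi$, define $x$ modulo $Q$ by \eqref{eq:poly}, using fixed representatives of the residue classes. Apply Proposition \ref{prop:period} with $W=u(x)W_Q$ and with $f_p$ from Lemma \ref{lem:zeta}. In $\mathcal D(\bchi)$ write the variable as $t+s\one$ with $t\in\mathfrak a$, insert \eqref{eq:mellin}, and integrate over $s$. Up to a bounded constant factor, this gives
\begin{equation*}
\mathcal D(\bchi)=\int_{\mathfrak a}\frac{\Xi(t)e^{-|t|^2}}{Z(t)}\int_0^\infty I_y(t)\,\varpi\Big(\frac y{y_0}\Big)\frac{dy}y\,dt,
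\qquad \varpi(y)=e^{-(\log y)^2/4r},\quad y_0=\Big(\frac{Q^n}N\Big)^r.
\end{equation*}
We apply the Cauchy--Schwarz inequality, and sum over the $\bchi$ with a given $x$ by Proposition \ref{prop:bessel}. The result is
\begin{equation}\label{eq:afterbessel}
\sum_{\bchi\in\mathcal C^r}|\mathcal D(\bchi)|^2\ll q^\varepsilon Q^{r^2}\sum_{x\in\mathcal R}\int_{[H]}|\phi_Q(hu(x))|^2\,\varpi\Big(\frac{|\det h|}{y_0}\Big)dh.
\end{equation}
Here $\mathcal R$ is any set of residues modulo $Q$ containing all the $x$ which occur. The integral depends only on $x$ modulo $Q$.

\subsection{Counting Polynomials}
The characters in $\mathcal C$ agree on $1+d\Z_p$, and $Q\mid d$. By \eqref{eq:postnikov}, their parameters are all congruent to one integer $c_0$ modulo $q/d$. Hence
\begin{equation*}
\prod_j(X-c(\chi_j))=(X-c_0)^r+\sum_{j=1}^rb_j(X-c_0)^{r-j},\qquad\text{with }(q/d)^j\mid b_j.
\end{equation*}
Let $\mathcal R$ correspond to all polynomials of this shape, and put $R=(q/d)^r$. For small $\delta_0$ we have $R\mid Q$ and $R\leq Q^c$. The set $\mathcal R$ is a union of residue classes modulo $R$, and $|\mathcal R|=Q^r(d/q)^{nr/2}$.

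In the range of \eqref{eq:goal} we have $1\ll y_0\ll(q/d)^{nr/2}$. Apply Theorem \ref{thm:red} with $y=2^jy_0$, $j\in\Z$, and sum against the weight $\varpi$. We find that the integral in \eqref{eq:afterbessel}, averaged over a class modulo $R$, is
\begin{equation*}
\ll1+(q/d)^{A(r+nr/2)}Q^{-c}.
\end{equation*}
This is $O(1)$ if $\delta_0$ is small enough in terms of $n$. So \eqref{eq:afterbessel} is
\begin{equation*}
\ll q^\varepsilon Q^{r^2+r}(d/q)^{nr/2}\ll q^\varepsilon d^{nr/2}.
\end{equation*}
Together with \eqref{eq:DD}, this proves \eqref{eq:goal}.

\section{Mass in the Cusp}\label{sec:cusp}
Every $x\in\cX$ has a representative with $|\det x_\infty|=1$ and with finite part in $K^pK$. Consider the unimodular lattice $\Z^nx_\infty$ and its dual. Let $\hgt(x)$ be the reciprocal of the length of the shortest non-zero vector in either. This function is right $K^pK$-invariant, and $\hgt(x)\gg1$. By reduction theory, the lattice has a basis $b_1,\dots,b_n$, with dual basis $b_1^*,\dots,b_n^*$, such that
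\begin{equation}\label{eq:reduced}
|b_i|\,|b_i^*|\asymp1,\qquad\hgt(x)^{-1}\leq|b_i|\ll\hgt(x).
\end{equation}

\begin{lemma}\label{lem:cusp}
There is a compact neighbourhood $\Omega$ of the identity in $\PGL_n(\R)$ such that the following bounds hold uniformly for all standard forms $\phi$, with $F=|\phi|^2$, and all $Y\geq1$.
\begin{itemize}
\item[(a)] $F(x)\ll\int_{\Omega K^p}F(xg)\,dg$.
\item[(b)] $\int_{\hgt(x)>Y}F(x)\,dx\ll Y^{-n}$.
\item[(c)] $\int_{F_K(x)>Y}F(x)\,dx\ll Y^{-1/(2n)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Being $\mathrm O(n)$-finite, $W_\infty$ is fixed by convolution with some function in $C_c^\infty(G(\R))$ \cite[Theorem 1]{HC}. Also $\prod_{\ell\neq p}W_\ell$ is fixed by a subgroup of finite index in $K^p$. Now apply the Cauchy--Schwarz inequality.

(b) In Proposition \ref{prop:RS}, let $\omega$ be the indicator function of $[Y^n,\infty)$. The sum of $a(m)$ over $m\leq|\det g|Y^{-n}$ is $O(|\det g|Y^{-n})$, so the right side is $O(Y^{-n})$. The inner integral on the left, at the point $x$, is a fixed multiple of
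\begin{equation*}
\int_Y^\infty\sum_{0\neq v\in\Z^n}e^{-\pi z^2|vx_\infty|^2}\,\frac{dz}z.
\end{equation*}
This is $\gg1$ if $\Z^nx_\infty$ has a non-zero vector shorter than $1/Y$. For the dual lattice, apply the same argument to the form $g\mapsto\phi((g^{\mathsf T})^{-1})$ in $\tilde\pi$.

(c) Put $\mathcal U=\Omega K^pK$. By (a), and since $\int F=1$, the value $F_K(x)$ is bounded by a constant times the number of $\gamma\in\PGL_n(\Q)$ with $x^{-1}\gamma x\in\mathcal U\mathcal U^{-1}$. Such a $\gamma$ comes from $\GL_n(\Z)$, and gives an automorphism of $\Z^nx_\infty$ of bounded norm. It sends each $b_i$ to a lattice vector of length $O(\hgt(x))$. By \eqref{eq:reduced} there are $O(\hgt(x)^{2n})$ such vectors. So $F_K(x)\ll\hgt(x)^{2n^2}$, and (c) follows from (b).
\end{proof}

\section{Equidistribution}\label{sec:equi}
Our aim in this section is the following bound.

\begin{prop}\label{prop:equi}
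There is $c_1=c_1(n)>0$ such that, if $R\leq Q^{c_1}$ and $\Psi:\cX\to[0,1]$ is measurable and right $K^pK(R)$-invariant, then
\begin{equation*}
\int_\cX|\phi_Q|^2\,\Psi\ll\int_\cX\Psi+Q^{-c_1}.
\end{equation*}
\end{prop}

For a standard form $\phi$ we write $F=|\phi|^2$, and $\mu$ for the probability measure $F\,dx$. The main step is the next lemma. The essential point in it is that $C$ does not depend on $\sigma$.

\begin{lemma}\label{lem:flat}
There is $C=C(n)$ with the following property. For every sufficiently large integer $\sigma$ there are an integer $L\geq\sigma$ and $c_2>0$, depending only on $n$ and $\sigma$, such that every $P^L$-invariant standard form satisfies
\begin{equation*}
\mu\{x:F_{K(P^\sigma)}(x)>P^C\}\ll_\sigma P^{-c_2}.
\end{equation*}
\end{lemma}

We first deduce the proposition, and then prove the lemma.

\subsection{Proof of Proposition \ref{prop:equi}}
Choose an integer $\rho\geq4C+2n^2+4$ so large that Lemma \ref{lem:flat} applies with $\sigma=2\rho+1$. We may assume that $Q$ is large. Let $P$ be the largest power of $p$ with $P^{2L}\leq Q$. By Lemma \ref{lem:inv}, the form $\phi=\phi_Q$ is $P^L$-invariant. If $c_1\leq1/(2L)$, then $\Psi$ is $K(P)$-invariant.

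Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ is the projection of $\Psi$ to the $\SL_n(\Q_p)$-invariant functions. Both terms are $K^pK(P)$-invariant. By strong approximation, $\Psi_0$ is the average of $\Psi$ over the fibres of the determinant map to the fixed finite group $\A^\times/\Q^\times(\A^\times)^n\det K^p$. So $0\leq\Psi_0\ll\int\Psi$, and $|\Psi_1|\leq1$.

Let $\mathcal A$ denote averaging over right translations by the group $\{1+t\xi^{n-1}:t\in P^{-\rho}\Z_p\}$. Its elements satisfy $\|1+t\xi^{n-1}\|=\max(1,|t|_p)^2\leq P^{2\rho}$. Hence $\mathcal A\Psi_1$ is $K(P^\sigma)$-invariant. By \eqref{eq:inv} and Lemma \ref{lem:flat},
\begin{equation*}
\int F\Psi=\int F\Psi_0+\int F_{K(P^\sigma)}\,\mathcal A\Psi_1\ll\int\Psi+P^{-c_2}+P^C\|\mathcal A\Psi_1\|_2.
\end{equation*}
Proposition \ref{prop:Oh} gives $\|\mathcal A\Psi_1\|_2^2=\langle\mathcal A\Psi_1,\Psi_1\rangle\ll P^{n^2-\rho/2}$. So the last term is $O(P^{-1})$. Since $P\gg Q^{1/(2L)}$, the proposition follows.

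\subsection{Inequalities for Densities}
Each $F_J$ is positive $\mu$-almost everywhere.

\begin{lemma}\label{lem:dens}
Let $J,J'$ be compact open subgroups of $G(\Q_p)$, and let $Y\geq1$. If $J'\subset J$, then $F_{J'}\leq[J:J']F_J$ everywhere. Each of the following holds outside a set of $\mu$-measure at most $1/Y$.
\begin{itemize}
\item[(a)] $F_J\geq1/Y$.
\item[(b)] $F_J\leq YF_{J'}$, if $J'\subset J$.
\item[(c)] $F_JF_{J'}\leq YF_{J\cap J'}F_{JJ'}$, if $JJ'$ is a group.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim holds because $F\geq0$. For the others, we use Markov's inequality and the fact that $F$ may be replaced by $F_J$ when it is integrated against a $J$-invariant function. This gives $\int F_J^{-1}d\mu\leq1$ in (a), and $\int F_JF_{J'}^{-1}d\mu\leq1$ in (b). In (c), averaging first over $J\cap J'$ and then over $J$ gives
\begin{equation*}
\int\frac{F_JF_{J'}}{F_{J\cap J'}F_{JJ'}}\,d\mu\leq\int\frac{F_JF_{J'}}{F_{JJ'}}\,dx\leq\int F_J\,dx=1.\qedhere
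\end{equation*}
\end{proof}

\subsection{Proof of Lemma \ref{lem:flat}}
Put $D=4n$, $s_0=9D$ and $S=2\sigma$, where $\sigma\geq s_0$ is large in terms of $n$. We may assume that $P\geq p^S$. For the rest of this section the symbol $\ll$ may depend on $S$, while $O_n(\cdot)$ does not. For a standard form, define
\begin{equation*}
g_s(x)=\log_PF_{K(P^s)}(x),\qquad\mathcal I(x)=\sum_{s=s_0+1}^{s_0+S}g_s(x).
\end{equation*}
Let $a=\diag(1,P,\dots,P^{n-1})$, so that $a\xi a^{-1}=P\xi$ and $\|a\|\leq P^n$. The translate $x\mapsto\phi(xa)$ of a $TP^{2n}$-invariant form $\phi$ is $T$-invariant. This follows from \eqref{eq:inv}, applied to $a^{-1}K(T)a$ and $a^{-1}za$.

\begin{lemma}\label{lem:step}
There is $C_1=C_1(n)>0$ with the following property. Let $\tilde\phi$ be a standard form, and suppose that $\phi(x)=\tilde\phi(xa)$ is $P^{s_0+S+3D}$-invariant. Let $\tilde\mu,\tilde{\mathcal I}$ and $\mu,\mathcal I$ be attached to $\tilde\phi$ and $\phi$. Then for every real $\Sigma$,
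\begin{equation*}
\tilde\mu\Big\{\tilde{\mathcal I}>\Big(1-\frac1{2S}\Big)\Sigma+C_1\Big\}^2\ll\mu\{\mathcal I>\Sigma\}+P^{-1/S}.
\end{equation*}
\end{lemma}

Assume this for the moment. Where $F_K\leq P$ we have $g_s\leq n^2s+1$, and so $\mathcal I\leq\Sigma_0:=S(n^2(s_0+S)+1)$. By Lemma \ref{lem:cusp}(c), every standard form satisfies $\mu\{\mathcal I>\Sigma_0\}\ll P^{-1/S}$. Define
\begin{equation*}
\Sigma_{j+1}=\Big(1-\frac1{2S}\Big)\Sigma_j+C_1,\qquad L_j=s_0+S+3D+2nj.
\end{equation*}
By Lemma \ref{lem:step} and induction, every $P^{L_j}$-invariant standard form satisfies $\mu\{\mathcal I>\Sigma_j\}\ll_jP^{-1/(2^jS)}$. The sequence $\Sigma_j$ tends to $2C_1S$. We fix $j=j(n,S)$ with $\Sigma_j\leq3C_1S$, and take $L=L_j$.

By Lemma \ref{lem:dens}(a) and (b), outside a set of measure $\ll P^{-1}$ every term of $\mathcal I$ is at least $-1$, and the terms with $\sigma<s\leq2\sigma$ are at least $g_\sigma-1$. Then $\mathcal I\geq\sigma(g_\sigma-2)$. So $g_\sigma\leq6C_1+2$ outside a set of measure $\ll P^{-1/(2^jS)}$. This proves Lemma \ref{lem:flat}, with $C=6C_1+2$.

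\subsection{Proof of Lemma \ref{lem:step}}
All densities and measures below are those of $\phi$, unless they carry a tilde. Write $\Sigma'=(1-\frac1{2S})\Sigma+C_1$, with $C_1$ still to be chosen.

\subsubsection{Two translates}
For $t\in\Z_p$, let $z_t=\exp(t\xi)$. We have $\|z_t\|\leq p^{O_n(1)}\leq P$. Put
\begin{equation*}
M_t=\Ad(z_ta)M,\qquad\mathcal I_t(x)=\sum_{s=s_0+1}^{s_0+S}\log_PF_{1+P^sM_t}(x),\qquad E_t=\{x:\mathcal I_t(x)>\Sigma'\}.
\end{equation*}
Since $F(x)=\tilde F(xa)$, we have $\mathcal I_0(x)=\tilde{\mathcal I}(xa)$, and so $\mu(E_0)=\tilde\mu\{\tilde{\mathcal I}>\Sigma'\}$. By \eqref{eq:inv}, $E_t=E_0z_t^{-1}$ and $\mu(E_t)=\mu(E_0)$. The Cauchy--Schwarz inequality now gives
\begin{equation*}
\mu(E_0)^2\leq\mathbb E_{t,t'\in\Z_p}\,\mu(E_t\cap E_{t'}).
\end{equation*}
The pairs with $|t-t'|_p\leq P^{-1/S}$ contribute at most $P^{-1/S}$. Fix any other pair.

We say that an inequality holds \emph{typically} if it fails only on a set of $\mu$-measure $\ll P^{-1/S}$. It suffices to prove that, typically,
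\begin{equation}\label{eq:contract}
\mathcal I_t+\mathcal I_{t'}\leq\Big(2-\frac1S\Big)\mathcal I+O_n(1).
\end{equation}
Indeed, if $2C_1$ exceeds the constant here, then \eqref{eq:contract} forces $\mathcal I>\Sigma$ on $E_t\cap E_{t'}$. The number of typical inequalities that we combine will be bounded in terms of $n$ and $S$.

\subsubsection{Passing to a quotient}
Let $V=M_n(\Q_p)/\Q_p[\xi]$, and denote images in $V$ by a bar. For $s_0\leq s\leq s_0+S$, say that a lattice $\mathcal M\subset M_n(\Q_p)$ has \emph{scale} $s$ if $P^{s+D}M\subset\mathcal M\subset P^{s-D}M$. We use the same term for lattices in $V$, with $\overline M$ in place of $M$.

Since $2(s-3D)\geq s+3D$, for all lattices $\mathcal M,\mathcal M'$ between $P^{s+3D}M$ and $P^{s-3D}M$ the set $1+\mathcal M$ is a group, and
\begin{equation}\label{eq:group}
(1+\mathcal M)(1+\mathcal M')=1+\mathcal M+\mathcal M'.
\end{equation}
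Suppose that $\mathcal M$ and $\mathcal M'$ have scales $s$ and $s'$, and have the same image in $V$. Then $|s-s'|\leq2D$. Since $M\cap\Q_p[\xi]=\Z_p[\xi]$, the two lattices become equal when we add $P^{s-3D}\Z_p[\xi]$ to each. By \eqref{eq:group} and \eqref{eq:inv}, this addition changes neither $F_{1+\mathcal M}$ nor $F_{1+\mathcal M'}$. So
\begin{equation*}
g(\overline{\mathcal M})=\log_PF_{1+\mathcal M}(x)
\end{equation*}
is well defined. We omit $x$ from the notation.

A lattice of scale $s$ in $V$ has a lift of scale $s$, namely its preimage in $P^{s-D}M$. These lifts respect sums, intersections and indices. Let $\cL,\cL'\subset V$ have a common scale. By Lemma \ref{lem:dens}(c), typically
\begin{equation}\label{eq:super}
g(\cL)+g(\cL')\leq g(\cL\cap\cL')+g(\cL+\cL')+1/S.
\end{equation}
Say that $\cL$ and $\cL'$ are \emph{$\lambda$-close} if $p^e\cL\subset\cL'\subset p^{-e}\cL$ for some $e$ with $p^e\leq P^\lambda$. In that case we compare both with $\cL\cap\cL'$, using the first claim and part (b) of Lemma \ref{lem:dens}. This shows that, typically,
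\begin{equation}\label{eq:lip}
|g(\cL)-g(\cL')|\leq n^2\lambda+1/S.
\end{equation}

\subsubsection{A common basis}
Complete $\xi$ to an $\mathfrak{sl}_2$-triple over $\Q$ with diagonal semisimple element. Then $M_n(\Q)$ is a direct sum of irreducible modules of dimensions $2j+1$, for $0\leq j<n$. The $j$-th has a basis $(\ad\xi)^iv_j$, $0\leq i\leq2j$, where $v_j$ is supported on the $j$-th superdiagonal. The last of these vectors is a multiple of $\xi^j$. Sending $v_j$ to $X^{2j-1}$ and $\ad\xi$ to $d/dX$, we obtain
\begin{equation*}
V\cong\bigoplus_{j=1}^{n-1}\{\text{polynomials in $X$ of degree less than }2j\}.
\end{equation*}
On the $j$-th summand, $\Ad(z_t)$ is the substitution $X\mapsto X+t$, and $\Ad(a)X^i=P^{j-1-i}X^i$. The isomorphism is defined over $\Q$ and depends only on $n$. As $P\geq p^S$, the lattice $\overline M$ is $O_n(1/S)$-close to the lattice spanned by the monomials.

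In the $j$-th summand take the basis
\begin{equation*}
b_{j,i}=(X+t)^i(X+t')^{2j-1-i}\qquad(0\leq i<2j).
\end{equation*}
For an integer vector $w=(w_{j,i})$, let $\cL(w)=\bigoplus P^{w_{j,i}}\Z_p\,b_{j,i}$. Put
\begin{equation*}
w^+_{j,i}=j-1-i,\qquad w^-_{j,i}=i-j.
\end{equation*}
The polynomial $b_{j,i}$ is $(t'-t)^{2j-1-i}(X+t)^i$ plus an integral combination of higher powers of $X+t$. So the matrix expressing the $b_{j,i}$ in terms of the $(X+t)^i$ is triangular and integral, and its diagonal entries have absolute value at least $P^{-2n/S}$. The same holds for the matrix expressing the $P^{j-1-i}b_{j,i}$ in terms of the $P^{j-1-i}(X+t)^i$. We may also exchange $t$ and $t'$, replacing $i$ by $2j-1-i$. It follows that
\begin{equation}\label{eq:close}
\overline M,\ \overline{M_t},\ \overline{M_{t'}}\quad\text{are $O_n(1/S)$-close to}\quad\cL(0),\ \cL(w^+),\ \cL(w^-)\quad\text{respectively.}
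\end{equation}
Note that $w^++w^-=-\one$. This is the source of the contraction.

\subsubsection{The midpoint inequality}
Let $w$ have entries in $[-n,3n]$. Since $S$ is large, $P^s\cL(w)$ has scale $s$, and we may define
\begin{equation*}
\cG(w)=\sum_{s=s_0+1}^{s_0+S}g(P^s\cL(w)),\qquad\Delta=g_{s_0+S}-g_{s_0}.
\end{equation*}
All the inequalities that follow hold typically. There are $S$ terms in each sum, so \eqref{eq:lip} and \eqref{eq:close} give
\begin{equation}\label{eq:GI}
\mathcal I=\cG(0)+O_n(1),\qquad\mathcal I_t=\cG(w^+)+O_n(1),\qquad\mathcal I_{t'}=\cG(w^-)+O_n(1).
\end{equation}
With maxima and minima taken entrywise, \eqref{eq:super} gives
\begin{equation}\label{eq:Gsuper}
\cG(w)+\cG(w')\leq\cG(\max(w,w'))+\cG(\min(w,w'))+1.
\end{equation}
By telescoping and \eqref{eq:lip},
\begin{equation}\label{eq:Gshift}
\cG(w+\one)-\cG(w)=g(P^{s_0+S}\cL(w+\one))-g(P^{s_0}\cL(w+\one))=\Delta+O_n(1).
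\end{equation}

Now let $w,w'$ have entries in $[-n,n]$, with $w+w'=-\one$. Let $m$ be the largest absolute value of an entry of $w-w'$, and suppose that $m\geq2$. After exchanging $w$ and $w'$ if necessary, some entry of $w-w'$ equals $m$. Let $e$ be the indicator vector of all such entries. Then
\begin{equation*}
\min(w,w'+(m-1)\one)=w-e,\qquad\max(w,w'+(m-1)\one)=w'+e+(m-1)\one.
\end{equation*}
Apply \eqref{eq:Gsuper} to this pair, and use \eqref{eq:Gshift} to remove $(m-1)\Delta$ from both sides. We get
\begin{equation*}
\cG(w)+\cG(w')\leq\cG(w-e)+\cG(w'+e)+O_n(1).
\end{equation*}
The new pair again has sum $-\one$ and entries in $[-n,n]$, and its two members are closer in $\ell^1$.

Starting from $(w^+,w^-)$, we reach $m=1$ after $O_n(1)$ steps. The maximum of the pair is then $0$, and its minimum is $-\one$. By \eqref{eq:Gsuper}, \eqref{eq:Gshift} and \eqref{eq:GI},
\begin{equation}\label{eq:midpoint}
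\mathcal I_t+\mathcal I_{t'}\leq\cG(0)+\cG(-\one)+O_n(1)=2\mathcal I-\Delta+O_n(1).
\end{equation}

It remains to bound $\Delta$ from below. By Lemma \ref{lem:dens}(b), each term of $\mathcal I$ is at most $g_{s_0+S}+1$. By Lemma \ref{lem:cusp}(c) we have $F_K\leq P$, and so $g_{s_0}\leq n^2s_0+1$. Hence $\Delta\geq\mathcal I/S-O_n(1)$. Inserting this in \eqref{eq:midpoint} gives \eqref{eq:contract}, and Lemma \ref{lem:step} is proved.

\section{Proof of Theorem \ref{thm:red}}

\subsection{Thickening the Orbit}
Put $\tau=\tau(x_0)$ and $F(g)=|\phi_Q(gu(x_0))|^2$. The group $\mathcal Z=1+R\Z_p[\tau]$ preserves the line of $\tau$-vectors, so $F$ is right $\mathcal Z$-invariant.

The rows $e_n\tau^j$, $0\leq j<n$, form a basis of $\Z_p^n$. So for each $k\in K(R)$ there is $z\in\mathcal Z$ with $e_nk=e_nz$. This shows that $K(R)$ is the product of its subgroups $K_r(R)u(R\Z_p^r)$ and $\mathcal Z$. Since $[H]_y$ is stable under $K_r(R)$, the left side of \eqref{eq:red} equals $\int_{[H]_y}F_{K(R)}(h)\,dh$.

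Let $\omega$ be the indicator function of $\Omega K^pK(R)$ in $\PGL_n(\A)$, scaled to have integral $1$. Then $\omega\ll R^{n^2}$. By Lemma \ref{lem:cusp}(a) and unfolding, the left side of \eqref{eq:red} is $\ll\int_\cX F\Theta$, where
\begin{equation}\label{eq:Theta}
\Theta(x)=\sum_{\gamma\in H(\Q)\backslash\PGL_n(\Q)}\ \int_{\substack{h\in H(\A)\\ y\leq|\det h|\leq2y}}\omega(h^{-1}\gamma x)\,dh.
\end{equation}
The function $\Theta$ is right $K^pK(R)$-invariant. Its integral over $\cX$ is the volume of $[H]_y$, which is $O(1)$.

\subsection{A Pointwise Bound}
Write $B=y+y^{-1}$.

\begin{lemma}\label{lem:Theta}
We have $\Theta(x)\ll R^{n^2}B^{2n+1}\hgt(x)^{n-1}$.
\end{lemma}

\begin{proof}
The function $\omega$ is supported in a fixed compact set, so each term of \eqref{eq:Theta} is $O(R^{n^2})$. We count the non-zero terms, choosing the representative of $x$ as in Section \ref{sec:cusp}.

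Let $E_n=\diag(0,\dots,0,1)$. The coset $H(\Q)\gamma$ is determined by the rank one idempotent $\epsilon=\gamma^{-1}E_n\gamma$. For a non-zero term, lift $\gamma$ to $G(\Q)$ and write $\gamma x=zhk$. Here $z\in\A^\times$, $h\in H(\A)$ has $|\det h|\asymp y$, and $k$ lies in a fixed compact set and has finite part in $K^pK$. Then $x^{-1}\epsilon x=k^{-1}E_nk$.

The finite places show that $\epsilon$ is integral. So $\epsilon=v^*v$, with an integral column $v^*$ and a primitive integral row $v$ proportional to $e_n\gamma$, and $vv^*=1$. The real place shows that $|vx_\infty|\,|x_\infty^{-1}v^*|\ll1$. Taking adelic norms in $e_n\gamma x=ze_nk$ gives $|vx_\infty|\asymp|z|$, and taking determinants gives $|z|^ny\asymp1$. Hence $vx_\infty$ and $x_\infty^{-1}v^*$ both have length $O(B)$.

Use the bases of \eqref{eq:reduced}. The $i$-th coordinates of these two vectors are integers of size $O(B/|b_i|)$ and $O(B|b_i|)$. So the number of pairs $(v,v^*)$ is
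\begin{equation*}
\ll B^{2n}\prod_{i=1}^n\max(|b_i|,|b_i|^{-1}).
\end{equation*}
If there is any pair at all, then $vv^*=1$ shows that for some $i$ both coordinates are non-zero. The corresponding factor of the product is then $O(B)$. Each of the other $n-1$ factors is $O(\hgt(x))$.
\end{proof}

\subsection{Final Steps}
Let $Y\geq1$, and suppose that $R\leq Q^{c_1}$. By Lemmas \ref{lem:Theta} and \ref{lem:cusp}(b), and a dyadic decomposition,
\begin{equation*}
\int_{\hgt>Y}F\Theta\ll R^{n^2}B^{2n+1}Y^{-1}.
\end{equation*}
For the remaining part, consider $x\mapsto\Theta(xu(x_0)^{-1})$, restricted to $\hgt(x)\leq Y$. This function is $K^pK(R)$-invariant, because $u(x_0)\in K$ normalizes $K(R)$. We divide it by the bound of Lemma \ref{lem:Theta} and apply Proposition \ref{prop:equi}. This gives
\begin{equation*}
\int_{\hgt\leq Y}F\Theta\ll1+R^{n^2}B^{2n+1}Y^{n-1}Q^{-c_1}.
\end{equation*}
Taking $Y=Q^{c_1/n}$ proves \eqref{eq:red}, with $A=n^2$ and $c=c_1/n$. This completes the proof of Theorem \ref{thm:red}, and with it the proofs of Theorems \ref{thm:coset} and \ref{thm:main}.

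\end{document}
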